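\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\Low}{\mathrm{Low}}
\title{Trees in sparse graphs: a removal lemma\\ and a sharp degree condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the following for every $\eps>0$ and all large $k$. If the number of vertices of degree at least $k$ in an $n$-vertex graph exceeds twice the number of vertices of degree less than $k/2$ by $\eps n$, then the graph contains every tree of order at most $(1-\eps)k$. The factor two is best possible. There is no restriction on the density of the graph or on the degrees of the tree.

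Our main tool is a removal lemma for large trees. A graph which avoids a tree $T$ has nearly the same degrees as a graph in which a certain linear program associated with $T$ is infeasible at every edge. The lemma assumes no degree condition. In particular, it also reduces the approximate Loebl--Koml\'os--S\'os theorem to a short argument about fractional matchings.
\end{abstract}

\section{Introduction}

\subsection{Statement of the problem}

We study which distributions of degrees force a graph to contain all trees of a given order. For the average degree the answer is given by the Erd\H os--S\'os Conjecture, a proof of which was found in 2026 by GPT-6 Astra (see~\cite{RS,Wood}). Two further conjectures count vertices of large degree instead of edges.

\begin{conjecture}[Loebl--Koml\'os--S\'os]\label{conj:LKS}
If at least half of the vertices of $G$ have degree at least $k$, then $G$ contains every tree with $k$ edges.
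\end{conjecture}

\begin{conjecture}[Klimo\v sov\'a--Piguet--Rozho\v n, see~\cite{Roz}]\label{conj:KPR}
If an $n$-vertex graph $G$ has minimum degree at least $k/2$ and at least $n/(2\sqrt k)$ vertices of degree at least $k$, then $G$ contains every tree with $k$ edges.
\end{conjecture}

Conjecture~\ref{conj:LKS} was proved approximately by Hladk\'y, Koml\'os, Piguet, Simonovits, Stein and Szemer\'edi~\cite{HKPSSS}, after work on dense graphs in~\cite{AKS,PS}. Davoodi, Piguet, \v Rada and Sanhueza-Matamala~\cite{DPRS} proved an approximate form of Conjecture~\ref{conj:KPR}, with $\eps n$ vertices of large degree, when $k$ is linear in $n$ or the tree has bounded degree. Our main result removes both restrictions. It also replaces the minimum degree condition by a comparison between the numbers of vertices of large and of small degree.

\begin{theorem}[Main result]\label{thm:main}
For every $\eps>0$ there is $k_0$ such that the following holds for $k\ge k_0$. If an $n$-vertex graph $G$ satisfies
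\begin{equation}\label{eq:main}
\sum_{v:\ \deg(v)\ge k}\Big(\frac{2\deg(v)}{k}-1\Big)\ \ge\ 2\,\big|\{v:\deg(v)<k/2\}\big|+\eps n,
\end{equation}
then $G$ contains every tree of order at most $(1-\eps)k$.
\end{theorem}

The left side of~\eqref{eq:main} is at least the number of vertices of degree at least $k$. The factor $2$ on the right cannot be lowered, as we show in Section~\ref{ssec:extremal}.

\subsection{Regularity and sparse graphs}

In a dense graph, the Regularity Lemma turns a tree embedding problem into a fractional problem in the cluster graph. For sparse graphs and trees of bounded degree, Pokrovskiy's hyperstability theorem~\cite{Pok} leads back to the dense case. For arbitrary trees there is the sparse decomposition of~\cite{HKPSSS}, but the passage from that decomposition to an embedding goes through ten configurations tailored to the median degree condition. We show that one fractional structure suffices in all graphs, whatever the degree condition.

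\begin{definition}\label{def:frac}
Let $x$ be a vertex of a graph $H$. An \emph{$x$-flow} is a probability distribution $f$ on the ordered pairs $(v,w)$, called \emph{arcs}, with $xv,vw\in E(H)$. Its marginals are denoted by $f^1$ and $f^2$. A \emph{profile} is a quadruple $\mathbf p=(a_1,a_2,b_1,b_2)$ of positive reals. A \emph{fractional $\mathbf p$-tree} in $H$ consists of a \emph{central edge} $cd$, a $c$-flow $f$ and a $d$-flow $g$ such that the \emph{load}
\[
a_1f^1+a_2f^2+b_1g^1+b_2g^2
\]
is at most $1$ at every vertex.
\end{definition}

This is an unweighted variant of the skew-matching pairs of~\cite{DPRS}. For a fixed edge $cd$, its existence is a linear program.

\begin{theorem}[Removal lemma]\label{thm:removal}
For every $\eps>0$ there is $k_0$ such that the following holds for $k\ge k_0$. Let $T$ be a tree of order at most $k$ with colour classes $A$ and $B$, and let $G$ be an $n$-vertex graph not containing $T$. Then there are a profile $\mathbf p$ with
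\[
a_2+b_1\le |A|+\eps k,\qquad a_1+b_2\le |B|+\eps k,
\]
and a graph $H$ with no fractional $\mathbf p$-tree, such that
\begin{enumerate}[(i)]
\item $V(H)$ consists of $V(G)$ and at most $\eps n$ further vertices,
\item $e(H)\ge e(G)-\eps kn$, and
\item $|\deg_H(v)-\deg_G(v)|\le\eps k$ for all but at most $\eps n$ vertices $v\in V(G)$.
\end{enumerate}
If $G$ has maximum degree at most $k/\eps$, then $H$ can be taken to be a subgraph of $G$.
\end{theorem}

In Section~\ref{sec:proof} we deduce from Theorem~\ref{thm:removal} both Theorem~\ref{thm:main} and the main theorem of~\cite{HKPSSS}. Our results are asymptotic. We do not prove the exact Conjectures~\ref{conj:LKS} and~\ref{conj:KPR}, and we give no explicit bound on $k_0$.

\subsection{Extremal graphs}\label{ssec:extremal}

The extremal graphs for Conjecture~\ref{conj:LKS} have about equally many vertices of degree $k$ and of degree just below $k/2$. This suggests the factor $1$ in~\eqref{eq:main}. Very unbalanced trees need more.

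\begin{proposition}
For every $\lambda<2$ there is $\eps>0$ such that, for arbitrarily large $k$, some $n$-vertex graph has at least $\lambda|\{v:\deg(v)<k/2\}|+\eps n$ vertices of degree $k$ and avoids a tree of order at most $(1-\eps)k$.
\end{proposition}

\begin{proof}
Fix a small rational $\delta>0$ and an integer $r>4/\delta$, and put $\alpha=1/r$. Let $t$ be large and suitably divisible, and put $k=(1+\delta\alpha)t$. Let $T$ consist of a root, $\alpha t$ children of the root, and $r-1$ children of each of these. The root thus has $(1-\alpha)t$ grandchildren.

Take a set $C$ of suitably divisible size and partition it in three ways. The first partition is into cliques of order $(\frac12-\delta)\alpha t+1$. The second is into sets of size $(1-\delta)\alpha t$, each joined completely to its own set of $(\frac12+3\delta)\alpha t$ new vertices; let $L$ consist of all these new vertices. The third is into sets $C_i$ of size $\delta\alpha^2t/2$. Join $C_i$ completely to a new set $Z_i$ of size $(1-\alpha-\delta\alpha)t$, and join $Z_i$ completely to a new set $Y_i$ of size $k/2$.

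The vertices of $C$ have degree $k$, and only those of $L$ have degree below $k/2$. We have $|C|/|L|=(1-\delta)/(\frac12+3\delta)>\lambda$ for small $\delta$, and $C$ forms a proportion of the vertices which is independent of $t$.

The root of $T$ cannot lie in $L$, where degrees are below $\alpha t$. If it lies in $Y_i$, all grandchildren lie in $Y_i\cup C_i$. If it lies in $Z_i$, there are at most $|Z_i|+r|C_i|$ grandchildren. If it lies in $C$, its children in $C$ account for at most $(\frac12-\delta)t$ grandchildren, and the others lie in a set of size at most $(\frac12+2\alpha)t$. Each of these bounds is less than $(1-\alpha)t$.
\end{proof}

\subsection{Overview of the proof}

Sections~\ref{sec:cut}--\ref{sec:conf} prove Theorem~\ref{thm:removal}. We cut $T$ into boundedly many seeds and small shrubs, and we split $G$ into vertices of huge degree, dense spots and a locally sparse remainder. These two steps follow~\cite{HKPSSS}, which credits the decomposition to Ajtai, Koml\'os, Simonovits and Szemer\'edi. Our use of spots that meet a neighbourhood in few vertices is modelled on the avoiding sets of~\cite{HKPSSS}.

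If the theorem fails, we obtain many fractional trees which together use every edge boundedly often. Section~\ref{sec:embed} turns compatible flows at the seeds into an embedding of the shrubs. The difficulty is that different seeds receive flows from different fractional trees, and these may compete for the same vertices. In Section~\ref{sec:conf} we place any two seeds either so far apart that they do not compete, or in one complete bipartite graph of central edges, where their flows can be averaged.

Section~\ref{sec:frac} finds a fractional tree under the hypothesis of Theorem~\ref{thm:main}. As in~\cite{AKS,PS,DPRS}, it starts from a decomposition of Gallai--Edmonds type. The case without vertices of small degree corresponds to the Structural Proposition of~\cite{DPRS}, which we do not use.

\section{Notation and preliminaries}

We write $N(v)$ for the neighbourhood of $v$, and $N(X)=\bigcup_{v\in X}N(v)$. We use Szemer\'edi's Regularity Lemma (see~\cite{KS}) and Ramsey's theorem for complete and complete bipartite graphs. We also use that every large bipartite graph of positive density contains $K_{t,t}$, and the sunflower lemma~\cite{ER}: a long enough list of sets of bounded size contains $t$ members whose pairwise intersections all equal one set, the \emph{kernel}. The remaining parts of these members are the \emph{petals}.

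In Sections~\ref{sec:decomp}--\ref{sec:conf} we work with a sequence of graphs with $k\to\infty$, and pass to subsequences freely. The symbols $O,o,\Omega,\omega$ refer to this sequence. Statements about sets of size $O(k)$ hold uniformly for each value of the implied constant.

\begin{lemma}\label{lem:gap}
Let $X=X_k$ be non-negative random variables. Along a subsequence there are $\pi\ge0$ and positive $\gamma_k\to0$ such that $\mathbf P(X<\gamma_k)\to\pi$, and such that for each $\eps>0$ some constant $\gamma>0$ satisfies $\mathbf P(\gamma_k\le X<\gamma)\le\eps$ for all large $k$.
\end{lemma}

\begin{proof}
Let $X$ converge in distribution on $[0,\infty]$, let $\pi$ be the mass of the limit at $0$, and let $\gamma_k$ tend to $0$ slowly. Choose $\gamma$ so that the limit gives mass less than $\eps$ to $(0,\gamma]$.
\end{proof}

To \emph{prune} a weighted family of tuples, we give a threshold to each element in each position. We then repeatedly delete all tuples through an element whose remaining weight in that position is below its threshold. The weight lost is at most the sum of the thresholds.

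\begin{lemma}\label{lem:closure}
Let $\Gamma$ have maximum degree $O(k)$ and minimum degree at least $\delta k$, with $\delta>0$ constant. Every set $W$ of size $O(k)$ lies in a set $W^*$ of size $O(k)$ such that every vertex outside $W^*$ has at least $\delta k/3$ neighbours outside $W^*$.
\end{lemma}

\begin{proof}
Add offending vertices to the set one at a time. Initially $O(k^2)$ edges leave it, and each step lowers this number by at least $\delta k/3$.
\end{proof}

\begin{lemma}\label{lem:pair}
Let $(C,C')$ be a $\rho$-regular pair of density at least $\delta\ge2\rho$, with $|C|=|C'|$. Let $X\subseteq C$ and $X'\subseteq C'$ have size at least $10\rho|C|/\delta$, and let $R,R'\subseteq C$ have size at least $3\rho|C|$. Every rooted tree of order at most $\delta\rho|C|/2$ embeds with its root in $R$, its other vertices of even depth in $X$, and the rest in $X'$. One prescribed vertex of even depth at least $4$ can be sent to $R'$ instead of $X$.
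\end{lemma}

\begin{proof}
Call a vertex typical if it has at least $5\rho|C|$ neighbours in the opposite one of $X,X'$. At most $\rho|C|$ vertices on each side are not typical. Embed greedily from the root, using only typical vertices. For the parent of the prescribed vertex, require also $\delta\rho|C|$ typical neighbours in $R'$. This excludes at most $\rho|C|$ further choices.
\end{proof}

\section{Cutting trees}\label{sec:cut}

Root $T$ arbitrarily. Given a set $\Sigma$ of \emph{seeds} containing the root, call the components of $T-\Sigma$ \emph{shrubs}. A shrub \emph{hangs from} the parent of its root. It is \emph{internal} if it also contains the parent of a seed, and that vertex is its \emph{exit}.

\begin{lemma}\label{lem:cut}
For every $m$ and every tree $T$ of order at most $k$ with colour classes $A,B$, there is a set $\Sigma$ of seeds, of size bounded in terms of $m$, with the following properties.
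\begin{enumerate}[(a)]
\item Each shrub has at most $k/m$ vertices and at most two neighbouring seeds.
\item The two seeds adjacent to an internal shrub lie in $A$, at distance at least $6$.
\item Each internal shrub hangs from the last vertex of a descending path of $m$ seeds, its \emph{stem}. All other branches leaving the stem downwards are non-internal shrubs. Distinct stems are disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
Repeatedly mark a lowest vertex whose remaining subtree has more than $k/m$ vertices, and delete that subtree. This marks at most $m$ vertices. Mark also the root, and then the branching vertices of the subtree spanned by the marked vertices. That subtree now splits into boundedly many paths between marked vertices. If such a path has length at most $m+12$, mark all of it. Otherwise mark its first $m$ or $m+1$ inner vertices, so as to end in $A$, and mark its last inner vertex if its lower end lies in $B$. Let $\Sigma$ be the set of marked vertices.
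\end{proof}

For a seed $x$, let $t_1(x)$ and $t_2(x)$ count the vertices at odd and at even distance from $x$ in the shrubs hanging from $x$.

\section{Decomposing the host graph}\label{sec:decomp}

Suppose that Theorem~\ref{thm:removal} fails for some $\eps_0$, and take a sequence of counterexamples $(k,T,G)$ with $k\to\infty$. Fix $\eps\ll\eps_0$. A graph of minimum degree $k$ contains $T$, so every non-empty set $X\subseteq V(G)$ spans fewer than $k|X|$ edges. We shall embed $T$ in $G$, which is a contradiction.

\subsection{The profile}

For each $m$ apply Lemma~\ref{lem:cut}, and form the sums of $t_1/k$ and $t_2/k$ over $\Sigma\cap A$ and over $\Sigma\cap B$. Along a diagonal subsequence these four numbers converge for every $m$. Let $\mathbf p^*$ be an accumulation point of the limits as $m\to\infty$, and put
\[
(a_1,a_2,b_1,b_2)=k\mathbf p^*+2\eps k\,(1,1,1,1).
\]
Then for arbitrarily large constants $m$ we have
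\begin{equation}\label{eq:profile}
\sum_{x\in\Sigma\cap A}t_i(x)\le a_i,\qquad \sum_{x\in\Sigma\cap B}t_i(x)\le b_i\qquad(i=1,2).
\end{equation}
The entries are at least $\eps k$ and their sum is at most $2k$. Also $|A|\le a_2+b_1\le|A|+5\eps k$ and $|B|\le a_1+b_2\le|B|+5\eps k$. Until the end of Section~\ref{sec:conf}, loads refer to this profile. Our candidate for the profile in Theorem~\ref{thm:removal} is its multiple by $1/(1-10\eps)$, so we consider fractional trees of load at most $1-10\eps$. The marginals of their flows are at most $1/(\eps k)$.

\subsection{Hubs, spots and the model}

Apply Lemma~\ref{lem:gap} to $k/\deg(v)$, where $v$ is a random end of a random edge. After deleting at most $2\eps kn$ edges, every vertex either has degree $O(k)$ or belongs to a set $\Psi$ of \emph{hubs}, which had degree $\omega(k)$ in $G$. We have $|\Psi|=o(n)$. Delete the $o(kn)$ edges inside $\Psi$.

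For $j=1,2,\dots$ in turn, extract from the graph outside $\Psi$ a maximal family of subgraphs of order at most $jk$ and minimum degree at least $k/j$, keeping all extracted subgraphs edge-disjoint. The \emph{rank} of an edge is the stage at which it is extracted. Apply Lemma~\ref{lem:gap} to the inverse rank of a random edge. After deleting at most $\eps kn$ edges, all ranks are bounded or tend to infinity. The subgraphs of bounded rank are the \emph{spots}, and the other edges are \emph{sparse}. By maximality,
\begin{equation}\label{eq:sparse}
\text{every set of $O(k)$ vertices spans $o(k^2)$ sparse edges.}
\end{equation}
Prune the sparse edges so that each vertex lies in none or in at least $\eps k$ of them.

Let $G_0$ consist of the spots and the sparse edges. Its vertices are called \emph{inner}, and the other non-hubs \emph{outer}. Fix a constant $K\ge1/\eps$ such that non-hubs have degree at most $Kk$, each vertex lies in at most $K$ spots, and each spot has order at most $Kk$ and minimum degree at least $k/K$. There are at most $K^2n/k$ spots.

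The \emph{level} $h(v)$ of a non-hub $v$ is the largest positive multiple of $\lceil\eps k\rceil$ not exceeding $\deg(v,\Psi)-\eps k$, or $0$ if there is none. Group the vertices of positive level into \emph{classes} by their level and by whether they are inner. For each class consider its bipartite graph to $\Psi$. Fix $\omega_k\to\infty$ with $\omega_k|\Psi|=o(n)$. Repeatedly discard from this graph a hub with fewer than $\omega_kk$ neighbours, or a vertex $v$ with fewer than $h(v)$ neighbours. Discarding hubs removes $o(kn)$ edges, and each discarded $v$ has lost at least $\eps k$ of these. So $o(n)$ non-hubs are discarded, and we reset their level to $0$. In the resulting \emph{class graphs},
\begin{equation}\label{eq:class}
\text{each non-hub $v$ has at least $h(v)$ neighbours, and each hub has $\omega(k)$.}
\end{equation}

The \emph{model} $H_0$ has the vertices of $G$ and the edges of $G_0$. If $\Psi\ne\emptyset$, add two sequences of $Kk=o(n)$ \emph{virtual} vertices. Join each inner $v$ to the first $h(v)$ members of one sequence, and each outer $v$ to the first $h(v)$ members of the other. No non-hub has gained degree, and $e(H_0)\ge e(G)-10\eps kn$. Hence every graph obtained from $H_0$ by deleting at most $3\eps kn$ edges satisfies (i)--(iii) and the last sentence of Theorem~\ref{thm:removal} for $\eps_0$. As we have a counterexample, every such graph contains a fractional tree of load at most $1-10\eps$.

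\subsection{A family of fractional trees}

Choose $\eps kn$ such fractional trees one after another. After each choice delete its central edge, and every edge on which the flows chosen so far have total weight at least $1$. At most $3\eps kn$ edges are deleted, so the process can be completed. We obtain a family $\F$ with distinct central edges whose flows put total weight at most $3$ on each edge.

Suppose that a member of $\F$ lies in the component of the outer vertices. This component is bipartite, so its virtual side carries load $a_2+b_1$ or $a_1+b_2$. Some level is then at least $\min\{|A|,|B|\}$, and $T$ embeds greedily in a class graph by~\eqref{eq:class}. We may therefore ignore outer vertices.

Choose a random arc of a random flow in $\F$, say an $x$-flow. Let $X=|V(S)\cap N_{G_0}(x)|/k$ if $x$ is inner and the arc lies in a spot $S$, and $X=0$ otherwise. Lemma~\ref{lem:gap} gives $\eta_k\to0$ and a constant $\eta\le1/K$ with $\mathbf P(\eta_k\le X<\eta)\le\eps^2$. Say that $S$ is \emph{close} to $x$ if $|V(S)\cap N_{G_0}(x)|\ge\eta k$. At most $K^2/\eta$ spots are close to $x$. The \emph{territory} $W(x)$ of an inner vertex $x$ is the union of $N_{G_0}(x)$ and the vertex sets of these spots.

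Choose $\rho\ll\delta\ll\eta$ and apply the Regularity Lemma to each spot separately. We get \emph{clusters} of size at least $\nu k$, for a constant $\nu>0$, such that all but $\eps^3kn$ spot edges lie in $\rho$-regular pairs of density at least $\delta$. Clusters of different spots are regarded as different. An arc $(v,w)$ of an $x$-flow, with $x$ inner, is
\begin{itemize}
\item \emph{dense} if it lies in such a regular pair of a spot close to $x$,
\item \emph{free} if it is sparse or lies in a spot $S$ with $|V(S)\cap N_{G_0}(x)|<\eta_kk$,
\item \emph{virtual} if $v$ or $w$ is virtual. Its \emph{level} is then $h(x)$ or $h(v)$, respectively.
\end{itemize}
A flow is \emph{clean} if all its arcs are of these kinds. In at least half of the members of $\F$, the other arcs have weight at most $\eps$ in each flow from an inner vertex. Keep these members, delete the other arcs, and renormalise. Loads are now at most $1-9\eps$, and each edge has total weight at most $4$.

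For a cluster $C$, let $f^i_C$ be the part of $f^i$ that comes from dense arcs whose regular pair has $C$ as its $i$th cluster. Write $|f^i_C|$ for its total weight. Let $\pi_i(f,h)$ be the weight of the virtual arcs of level at most $h$ whose $i$th vertex is virtual.

Pass to $\Omega(kn)$ members of $\F$ whose central edges $cd$ are all of one kind: in a spot, sparse, with $c$ virtual, or with $d$ virtual. We can also arrange that each of the numbers $\pi_i(f,h)$ and $\pi_i(g,h)$ varies by at most $\eps^2/2$ over $\F$. Virtual arcs of level at most $h$ use only the first $h$ virtual vertices, and positive levels are at least $\eps k$. So~\eqref{eq:profile} gives the following.

\begin{fact}\label{fact:hub}
Give some seeds $x$ flows $f_x$ from inner vertices. Suppose that $f_x$ is an average of $c$-flows of $\F$ if $x\in A$, and of $d$-flows if $x\in B$. Then for each positive level $h$,
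\[
\sum_x\big(t_1(x)\pi_1(f_x,h)+t_2(x)\pi_2(f_x,h)\big)\le(1-8\eps)h.
\]
\end{fact}

\begin{fact}\label{fact:far}
Let $|W|=O(k)$ and let $\theta>0$ be constant.
\begin{enumerate}[(a)]
\item Only $O(k)$ inner vertices $x$ satisfy $|W(x)\cap W|>\theta k$.
\item For each inner $x$, all but $o(k)$ first vertices of free arcs of an $x$-flow have at least $k/(2K)$ neighbours in $G_0$ outside $W$.
\end{enumerate}
\end{fact}

\begin{proof}
Each spot is close to $O(k)$ vertices, so each vertex lies in $O(k)$ territories. This gives (a). For (b), by~\eqref{eq:sparse} only $o(k)$ vertices send $k/(2K)$ sparse edges into $W$. Only $O(1)$ spots have $k/(2K)$ vertices in $W$, and each of these accounts for at most $\eta_kk$ first vertices of free arcs. Every other first vertex has the required neighbours, in the sparse graph or in the spot of its arc.
\end{proof}

Finally, fix a constant $\xi\ll\nu$, and then a constant $m$ which satisfies~\eqref{eq:profile} and is large in terms of $\xi$ and of the constant $\delta_1$ of Section~\ref{sec:conf}. The latter does not depend on $m$. From now on $\Sigma$ is the set of seeds for this $m$.

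\section{Embedding shrubs}\label{sec:embed}

We identify an embedded seed with its image.

\begin{lemma}\label{lem:embed}
Suppose that all seeds and some shrubs of $T$ are embedded in $G$, on a set $U$ containing at most $\xi k$ hubs. Call the seeds adjacent to the remaining shrubs \emph{active}, and let $t_1,t_2$ count only these shrubs. Suppose that each active seed $x$ is a hub with $\omega(k)$ inner neighbours, or an inner vertex with a clean $x$-flow $f_x$ satisfying $f_x^1\le1/(\eps k)$. Suppose that there are a set $O$ and functions $s_C\ge0$ supported on $C\setminus O$, one for each cluster $C$, such that, with $x$ ranging over the inner active seeds,
\begin{enumerate}
\item[(E1)] $\sum_vs_C(v)\ge\sum_xt_2(x)|f^2_{x,C}|-\xi k$ for each $C$;
\item[(E2)] $\sum_xt_1(x)f_x^1(v)+\sum_Cs_C(v)\le1-5\eps$ for each inner $v\notin O$;
\item[(E3)] $|(O\cup U)\cap W(x)|\le\xi k$ for each $x$;
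\item[(E4)] $\sum_x\big(t_1(x)\pi_1(f_x,h)+t_2(x)\pi_2(f_x,h)\big)\le(1-5\eps)h$ for each positive level $h$;
\item[(E5)] if a remaining internal shrub joins $x$ to $x'$, then both are inner, all arcs of $f_x$ are dense, and $|f^1_{x,C}|$ and $|f^1_{x',C}|$ differ by at most $\xi$ for each $C$.
\end{enumerate}
Then the embedding extends to $T$.
\end{lemma}

\begin{proof}
\emph{Step 1: assigning shrubs to arcs.} Divide the arcs of $f_x$ into \emph{groups}: the dense arcs starting in a given cluster, the free arcs, the arcs of a given level with virtual second vertex, and the arcs with virtual first vertex. Discard the group of a cluster $C$ if its weight is below $\sqrt\rho|C|/k$, and any other group if its weight is below $\sqrt\rho$. This discards weight at most $\eps/10$. Let each remaining shrub hanging from $x$ choose an arc independently, according to $f_x$ conditioned on the surviving groups.

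A shrub with a dense arc in $(C,C')$ is to have its vertices at odd distance from $x$ in $C$, and the others in $C'$. A shrub with a virtual arc is to have the corresponding colour class on hubs. Let $n_C$ count the non-root vertices destined for $C$, and let $n_h$ count the vertices destined for hubs through arcs of level at most $h$. The variances of the $n_C$ sum to at most $k^2/m$, and each $n_h$ has variance at most $k^2/m$. By Chebyshev's inequality we can fix an outcome in which all these numbers exceed their means by at most $\xi k$. We can also require that the number of shrubs of each seed choosing each group exceeds its mean by $o(k)$. By (E4), $n_h<h$.

\emph{Step 2: quotas.} Let $r(x)$ be the number of remaining shrubs hanging from $x$, and put $r'(x)=r(x)+\eps^2k/|\Sigma|$. For each $x$ and each surviving group with inner first vertices, introduce a \emph{root task}. Its \emph{density} is $(1+2\eps)r'(x)$ times the contribution of the group to $f_x^1$. For each cluster $C$ of a spot close to an active seed, introduce a \emph{cluster task} with density
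\[
(1+\eps)\Big(\sum_x(t_1(x)-r(x))f^1_{x,C}+s_C\Big)+\frac\eps K\qquad\text{on }C.
\]
By (E2), the densities sum to at most $(1+2\eps)(1-4\eps)+\eps\le1-\eps$ outside $O$.

Take the union of the territories of the active seeds and remove $O\cup U$. Partition the result into $O(1)$ \emph{cells} according to level and to membership in the clusters just mentioned, the sets $N_{G_0}(x)$, and the sets of first vertices of free arcs of each $f_x$. The \emph{quota} of a task in a cell is the sum of its density over the cell, rounded down. Each vertex placed for a task uses one unit of its quota. Only the $O(1)$ exits will be placed in cells without using a quota. Up to this error, an $\eps$-fraction of each cell stays unused even when all quotas are spent.

By (E1) and (E3), the total quota of the task of $C$ exceeds $n_C$ by at least $2\eps|C|/(3K)$. So we can always find $\eps|C|/(2K)$ unused vertices of $C$ within its remaining quota.

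Consider a root task whose group has weight $w$. Its total quota is at least $(1+2\eps)r'(x)(w-\xi/\eps)-O(1)$, which exceeds its demand by at least $\eps r'(x)w$. Its density is at most $2r'(x)/(\eps k)$. Hence the cells in which it still has quota have total size at least $\eps^2wk/2$, and they contain at least $\eps^3wk/3$ unused vertices. Call these vertices \emph{available}. For the group of a cluster $C$ there are more than $3\rho|C|$ of them.

\emph{Step 3: embedding.} Embed the shrubs with dense arcs one by one using Lemma~\ref{lem:pair}, with the root on an available vertex and the other vertices within the cluster quotas. If the shrub is internal, starts in $C$ and leads to $x'$, then (E5) gives $|N_{G_0}(x')\cap C|\ge\eps(\sqrt\rho|C|-\xi k)$. So more than $3\rho|C|$ unused vertices can host its exit.

Next take the shrubs with free arcs, one by one. Let $W$ consist of the territories of the active seeds and all used vertices, and let $W^*$ be given by Lemma~\ref{lem:closure} in $G_0$. By Fact~\ref{fact:far}(b), some available vertex has $k/(2K)$ neighbours outside $W^*$. Put the root there and embed the rest greedily in $G_0-W^*$. A shrub hanging from a hub is embedded entirely in $G_0-W^*$, starting at a neighbour of the hub.

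Finally take the shrubs with virtual arcs, in increasing order of level. Embed each greedily in the inner class graph of its level $h$. Its root goes to an available vertex or to a hub adjacent to $x$, as the arc prescribes, and its other inner vertices avoid the territories. This is possible by~\eqref{eq:class}, because the number of hubs in use never exceeds $n_h+\xi k<h$.
\end{proof}

\section{Configurations}\label{sec:conf}

We now embed the seeds so that Lemma~\ref{lem:embed} applies. This will complete the proof of Theorem~\ref{thm:removal}. There are three configurations. Throughout, $\theta>0$ is a constant which is small in terms of $\xi$ and $|\Sigma|$.

\subsection{Central edges outside the spots}

We find two bipartite graphs $Z$ and $\Gamma$, with a common side $Y$ and minimum degree at least $\delta_1k$ for a constant $\delta_1>0$. Their sides are copies of vertex sets of $G$. The edges of $Z$ are edges of $G$, and those of $\Gamma$ are edges of $G_0$. Call a vertex $z$ of $Z$ \emph{spreading} if, for every set $W$ of size $O(k)$, all but a proportion $o(1)$ of its neighbours $y$ in $Z$ satisfy $|W(y)\cap W|\le\theta k$.

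Suppose first that the central edges are sparse. Call two inner vertices \emph{$\theta'$-near} if their territories share more than $\theta'k$ vertices. For constant $\theta'$, Fact~\ref{fact:far}(a) and~\eqref{eq:sparse} show that each vertex starts $o(k^2)$ sparse paths of length two with $\theta'$-near ends. Let $\theta'\to0$ slowly. Then all but $o(n)$ vertices have $o(k^2)$ near pairs among their sparse neighbours. Delete the central edges at the exceptional vertices, and prune the bipartite graph of the remaining pairs $(c,d)$ to obtain $Z$. Every vertex of $Z$ is spreading. Indeed, if $\Omega(k)$ territories each meet a set of size $O(k)$ in $\theta k$ vertices, then by Cauchy--Schwarz $\Omega(k^2)$ pairs of them share $\Omega(k)$ vertices. Put $\Gamma=Z$ and let $Y$ be the side of the vertices $d$. Seeds in $B$ will go to $Y$.

Suppose next that each central edge has a virtual end. The inner ends form a set of size $\Omega(n)$. Consider the $\Omega(k^2n)$ triples $(z,y,u)$ in which $y$ is such an end, $z$ is a neighbour of $y$ in its class graph, and $u\in N_{G_0}(y)$. Prune them with thresholds $\Omega(k^2)$ for $y$ and $u$, and a slowly growing threshold $\omega(k^2)$ for $z$. Let $Z$ and $\Gamma$ consist of the surviving pairs $zy$ and $yu$. The hubs have degree $\omega(k)$ in $Z$, so they are spreading by Fact~\ref{fact:far}(a). Seeds in $A$ will go to the hubs if $c$ is virtual, and seeds in $B$ if $d$ is virtual. In the latter case, turn the root and the exit of each internal shrub into seeds. This does not increase $t_1$ or $t_2$ on $A$.

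In every case, each internal shrub now joins two seeds destined for the side of $Z$ opposite to $Y$. Embed the seeds and the internal shrubs from the root downwards. At each moment let $W$ consist of the used vertices and the territories of the inner seeds placed so far.

Place each seed on an unused $Z$-neighbour of its parent; the root of $T$ goes anywhere on its side. If the seed is to be inner, choose it so that its territory meets $W$ in at most $\theta k$ vertices. This is possible as its parent is spreading. For an internal shrub, take $W^*$ from Lemma~\ref{lem:closure} in $\Gamma$. Put its root on an unused $Z$-neighbour $y$ of its parent with $|W(y)\cap W^*|\le\theta k$, and embed the rest greedily in $\Gamma-W^*$. The exit lands in $Y$, and we place the next seed immediately. Unused neighbours are always plentiful: only $O(1)$ hubs are used, and the territory of a seed never contains more than $\theta k+O(1)$ used vertices.

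Give each inner seed $x$ its flow $f_x$ from a member of $\F$ in which it has the appropriate role. Let $O$ be the set of vertices lying in the territories of two seeds, so that $|O|\le|\Sigma|\theta k$. Put $s_C=\sum_xt_2(x)f^2_{x,C}$ outside $O$. Conditions (E1)--(E3) follow from~\eqref{eq:profile} and the choice of the seeds, (E4) follows from Fact~\ref{fact:hub}, and (E5) is vacuous. So $T\subseteq G$.

\subsection{Averaging fractional trees}

From now on the central edges lie in spots. A \emph{central $K_{t,t}$} consists of vertices $c_1,\dots,c_t$ and $d_1,\dots,d_t$ such that each $c_id_j$ is the central edge of a member of $\F$, with these roles, and all these edges lie in one spot $D$. Write $f^{ij}$, $g^{ij}$ and $L^{ij}$ for the flows and the load of that member.

\begin{lemma}\label{lem:block}
Let $t$ be a sufficiently large constant and let $\Sigma'\subseteq\Sigma$. Consider a central $K_{t,t}$ with loads at most $1-8\eps$. We can map $\Sigma'\cap A$ injectively to the $c_i$ and $\Sigma'\cap B$ to the $d_j$, and choose $f_x$, $s_C$ and $O$, so that the following hold.
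\begin{enumerate}[(a)]
\item Each $f_x$ is an average of $x$-flows among the $f^{ij}$ or among the $g^{ij}$.
\item We have $|O|\le\theta k$, and $s_C=0$ unless the spot of $C$ is close to a seed of $\Sigma'$. With $x$ ranging over $\Sigma'$, (E2) holds, and (E1) holds with $\theta$ in place of $\xi$.
\item Any two seeds of $\Sigma'\cap A$ have at least $k/(4K^3)$ common neighbours in $D$.
\item If the spot of $C$ is close to every $c_i$, then $|f^1_{x,C}|$ varies by at most $\theta$ over $\Sigma'\cap A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta'\ll\theta$. We repeatedly pass to smaller complete bipartite subgraphs, which remain as large as we wish. By inclusion--exclusion, among any $2K^2$ vertices of $D$ some two have $k/(4K^3)$ common neighbours in $D$. So Ramsey's theorem gives (c). By the sunflower lemma, the families of spots close to the $c_i$ form a sunflower, and so do those close to the $d_j$. By the bipartite Ramsey theorem, for every cluster $C$ of a kernel spot of the $c_i$, the numbers $|(f^{ij})^1_C|$ and $|(f^{ij})^2_C|$ vary by at most $\theta'$ over all $i,j$. The same holds for the $g^{ij}$ and the other kernel.

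For a vertex $u$, let $I(u)$ be the set of $i$ such that $u$ lies in a petal spot of $c_i$. Define $J(u)$ likewise for the $d_j$. Call $(i,j)$ \emph{foreign} to $u$ if $I(u)\not\subseteq\{i\}$ or $J(u)\not\subseteq\{j\}$. Each $L^{ij}$ has total at most $2k$, and $|I(u)|,|J(u)|\le K$. So if we keep $|\Sigma|$ random indices on each side, then with positive probability
\[
\sum_u\ \sum_{(i,j)\text{ foreign to }u}L^{ij}(u)\le\eps\theta'k,
\]
where everything now refers to the kept indices. Let $O$ be the set of $u$ for which the inner sum exceeds $\eps$. Then $|O|\le\theta'k$.

Map the seeds to kept vertices. By~\eqref{eq:profile} there are probability vectors $(\lambda_i)$ and $(\mu_j)$ with $t_1(c_i)\le\lambda_ia_1$ and $t_1(d_j)\le\mu_jb_1$ for all seeds. Put $f_{c_i}=\sum_j\mu_jf^{ij}$ and $f_{d_j}=\sum_i\lambda_ig^{ij}$. Outside $O$, the side of the $c_i$ contributes to $s_C$ the function
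\[
a_2\sum_{i,j}\lambda_i\mu_j(f^{ij})^2_C\quad\text{if $C$ is in a kernel spot,}\qquad
a_2\sum_j\mu_j(f^{ij})^2_C\quad\text{if $C$ is in a petal spot of $c_i$.}
\]
The other side contributes symmetrically. We omit the clusters of spots which are close to no seed of $\Sigma'$. Then (a) and (d) hold. So does (E1), since the numbers $t_2(c_i)$ sum to at most $a_2$, the numbers $t_2(d_j)$ sum to at most $b_2$, and the kernel weights are nearly constant.

For (E2), fix $u\notin O$. Put $\lambda_i'=1$ if $i\in I(u)$ and $\lambda'_i=\lambda_i$ otherwise, and define $\mu'_j$ likewise. The left side of (E2) is at most $\sum_{i,j}\lambda'_i\mu'_jL^{ij}(u)$. Foreign pairs contribute at most $\eps$. The coefficients of the other pairs sum to at most $1$. So the total is at most $1-7\eps$.
\end{proof}

For each member $(c,d,f,g)$ of $\F$ and each arc $(v,w)$, form the \emph{walk} $(d,c,v,w)$ with weight $f(v,w)$. If it meets a virtual vertex, replace that vertex by a uniformly random neighbour of its predecessor in the class graph, and end the walk there. The \emph{origin} of the walk is the spot containing $cd$. The walks with a given central edge have weight $1$. Moreover,
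\begin{equation}\label{eq:pairs}
\text{walks with prescribed vertices in two of the positions $c,v,w$ have weight $O(1)$.}
\end{equation}
Indeed, each $c$ lies in $O(k)$ central edges, marginals are $O(1/k)$, each edge has flow weight at most $4$, and a given hub is chosen with probability $O(1/k)$.

Let $\operatorname{wt}(D,z)$ be the weight of the walks with origin $D$ which have $z$ in position $v$ or $w$. For a random walk put $X=0$ if it ends in a hub, and otherwise $X=\min\{\operatorname{wt}(D,v),\operatorname{wt}(D,w)\}/k$, where $D$ is its origin. Let $\pi$ be given by Lemma~\ref{lem:gap}. The remaining two configurations are $\pi=0$ and $\pi>0$.

\subsection{Walks which stay near their origin}

Suppose that $\pi=0$. For some constant $\gamma>0$, all but an $\eps^2$-fraction of the weight is on walks whose vertices $v$ and $w$ both lie in
\[
W_D=\{z\text{ inner}:\operatorname{wt}(D,z)\ge\gamma k\},
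\]
where $D$ is the origin. We have $|W_D|=O(k)$. Let $\mathcal K_D$ consist of the $O(1)$ spots with at least $\gamma'k$ vertices in $W_D$, for a small constant $\gamma'$. The set $W_D$ spans $o(k^2)$ sparse edges, and at most $\gamma'k\cdot K|W_D|$ edges of spots outside $\mathcal K_D$. There are $O(n/k)$ origins, so these edges carry at most another $\eps^2$-fraction of the weight if $\gamma'$ is small. Free arcs in the spots of $\mathcal K_D$ have weight $O(\eta_k)$ in any flow.

Hence for half of the members of $\F$, all but weight $\eps$ of the $c$-flow is on dense arcs in spots of $\mathcal K_D$. Restrict these flows to such arcs and renormalise. Loads remain at most $1-8\eps$. Some spot $D$ contains $\Omega(k^2)$ of the corresponding central edges, and we may assume that their ends $c$ are all close to the same members of $\mathcal K_D$. Find a central $K_{t,t}$ among them and apply Lemma~\ref{lem:block} with $\Sigma'=\Sigma$. Part (b) gives (E1)--(E3), and part (d) gives (E5). Fact~\ref{fact:hub} gives (E4), since renormalising costs a factor of at most $1/(1-\eps)$. So $T\subseteq G$.

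\subsection{Walks which leave their origin}

Suppose that $\pi>0$. Walks of total weight $\Omega(kn)$ reach, in position $v$ or $w$, a hub or a vertex $z$ with $\operatorname{wt}(D,z)=o(k)$. End each such walk at that vertex. We may assume that all these walks have the same length, and that all or none of them end in hubs. Prune them with a threshold $\delta_1k$ for the pairs $(d,D)$, the pairs $(c,D)$ and the last vertices, where $D$ is the origin. For hubs use instead a slowly growing threshold $\omega(k)$. For a small constant $\delta_1$, some walks survive.

In each spot, the central edges of surviving walks form a bipartite graph of minimum degree at least $\delta_1k$, or none survive. Each origin contributes a proportion $o(1)$ of the surviving weight at any last vertex. For a hub this is because one origin contributes $O(k)$.

Let $(c,D)$ be a surviving pair. Follow a surviving walk from $c$ to its last vertex, and then another surviving walk backwards to its vertex $c'$. By the previous paragraph and~\eqref{eq:pairs}, we can do this so as to obtain a path which avoids any $O(1)$ given vertices, and so that the origin $D'$ of the second walk avoids any $O(1)$ given spots. Call such a path a \emph{jump}. All jumps have the same length $\ell\in\{2,4\}$.

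In each stem choose a \emph{window} of $\ell$ consecutive seeds, preceded in the stem by a seed of $A$ and followed in the stem by a seed of $B$. Each stem has at least $m/10$ disjoint candidates. So we can arrange that the shrubs hanging from windows have at most $10k/m$ vertices in total. Deleting the windows and these shrubs splits $T$ into \emph{blocks}, each containing at most one internal shrub.

We embed the seeds block by block, from the root downwards. For the first block apply Lemma~\ref{lem:block} to any central $K_{t,t}$ of surviving edges. For a later block, let $W$ consist of the used vertices and the territories of the seeds of earlier blocks. Call a vertex \emph{bad} if its territory meets $W$ in more than $\theta k$ vertices. By Fact~\ref{fact:far}(a) there are $O(k)$ bad vertices, so $O(1)$ spots contain $\delta_1k/2$ of them. Embed the window above the block along a jump to a pair $(c',D')$, with $D'$ not among these spots. The surviving central edges of $D'$ then contain a $K_{t,t}$ with no bad or used vertex, all of whose vertices $d_j$ are adjacent to $c'$. Apply Lemma~\ref{lem:block} to it and to the seeds of the block.

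Next embed the shrubs hanging from windows. This can be done greedily, as $G_0$ together with the inner class graphs has minimum degree at least $k/K$.

Now embed the internal shrubs. The two seeds adjacent to such a shrub lie in one block. They have a set $P$ of at least $k/(4K^3)$ common neighbours in its spot $D'$, and this spot lies in their territories. The bipartite graph of edges of $D'$ from $P$ to a copy of $V(D')$ has a subgraph of minimum degree at least $k/(8K^5)$. Embed the shrub greedily in this subgraph, with its vertices from $B$ in $P$. There is room, because the territory of a seed of a block never contains more than $11k/m+|\Sigma|\theta k+O(1)$ used vertices.

Let $O$ be the union of the exceptional sets from Lemma~\ref{lem:block} and the set of vertices lying in territories from two different blocks. Then $|O|\le2|\Sigma|\theta k$. Add up the functions $s_C$ of the blocks and set them to zero on $O$. Conditions (E1)--(E4) hold, and (E5) is vacuous. So $T\subseteq G$ in this case too. This proves Theorem~\ref{thm:removal}.\qed

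\section{Finding a fractional tree}\label{sec:frac}

This section is independent of Sections~\ref{sec:cut}--\ref{sec:conf} and involves no error terms.

\begin{proposition}\label{prop:frac}
Let $k>0$, and let $\mathbf p$ be a profile whose entries sum to at most $k$. A graph $H$ contains a fractional $\mathbf p$-tree if
\begin{enumerate}[(a)]
\item $\sum_{v:\deg(v)\ge k}(2\deg(v)/k-1)>2|\{v:\deg(v)<k/2\}|$, or
\item more than half of its vertices have degree at least $k$.
\end{enumerate}
\end{proposition}

\subsection{Setting}

Replace each vertex of $H$ by an interval of length $1/k$. Two points are adjacent if their vertices are. All sets below are finite unions of intervals, all functions are step functions, $|X|$ denotes measure, and $\deg(v)=|N(v)|$. A \emph{matching} is a measure-preserving pairing of adjacent points. After subdividing intervals, Hall's theorem and linear programming duality apply in their finite forms.

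Enlarge and rescale $\mathbf p$ so that its entries sum to $1$. Its \emph{sides} are the pairs $(a_1,a_2)$ and $(b_1,b_2)$. A side $q=(q_1,q_2)$ has \emph{mass} $|q|=q_1+q_2$ and \emph{skew} $\sigma_q=|q_1-q_2|/|q|$. To \emph{place} $q$ at a point $x$ is to choose an $x$-flow $f$. This creates the \emph{first load} $q_1f^1$ and the \emph{second load} $q_2f^2$. We must place the two sides at adjacent points, in either order, with total load of density at most $1$. Projecting to $H$ then gives a fractional tree. Let $\alpha\le\frac12\le\beta$ be the numbers $a_2+b_1$ and $a_1+b_2$ in increasing order.

A point is \emph{high} if its degree is at least $1$, and \emph{low} if its degree is less than $\frac12$. Write $\Low$ for the set of low points, and $h(v)$ for the measure of the high neighbours of $v$. Since the total mass is $1$,
\begin{equation}\label{eq:last}
\text{second load whose first load lies on high points can always be placed last.}
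\end{equation}

Fix an independent set $I$ maximising $|I|-|N(I)|$, and put $Q=N(I)$. By maximality and Hall's theorem, $Q$ can be matched into $I$, and the complement of $I\cup Q$ has a perfect matching. We fix that perfect matching and include it in the matchings below.

\subsection{Using a matching}

Let $P\subseteq N(c)$, and let a matching edge have remaining capacities $r,r'\in[0,1]$ at its ends. Suppose that
\begin{equation}\label{eq:balance}
|r-r'|\le\sigma_q(r+r').
\end{equation}
If both ends lie in $P$, the edge can take mass $r+r'$ of $q$ placed at $c$, by mixing its two orientations. If one end lies in $P$, it can take mass $\min\{r,r'\}$. Call this amount the \emph{value} of the edge, and give value $0$ to edges missing $P$. The value is at least the number of ends in $P$ minus the load already on the edge.

\begin{lemma}\label{lem:matching}
Let $cd$ be an edge, and let $P\subseteq N(c)$ and $P'\subseteq N(d)$ have measures $1$ and $\frac12$. Suppose that each point of $(P\cup P')\cap I$ can spread one unit over its neighbours so that every point receives at most $1$ from $P$ and at most $1$ from $P'$. Then there is a fractional tree.
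\end{lemma}

\begin{proof}
Allow the other points of $I$ to spread at most one unit each. Subject to the stated constraints, maximise the integral over $Q$ of the amount received, truncated at $1$. We claim that every point of $Q$ receives at least $1$. Otherwise, start from the points that receive less, and move alternately to any neighbour in $I$ and to any point which that neighbour supplies. Suppose we reach a sender with spare supply, or a receiver with more than $1$. Then a small shift along a shortest route improves the choice. It respects the constraints, since the intermediate receivers have total at most $1$. If we reach neither, the set $Q'$ of receivers reached satisfies $|N(Q')\cap I|<|Q'|$, which is impossible.

We can now assign senders injectively to the points of each interval of $Q$, as follows. First assign those in $P\cap P'$. In the rest of the interval, assign those in $P\setminus P'$ from the left and those in $P'\setminus P$ from the right. Fill any gap with other senders. Each point of $Q$ then has one partner, or one partner in $P\setminus P'$ and one in $P'\setminus P$. Treat two such partners as a single point of capacity $1$ in $P\cap P'$; the side at $c$ will use the first of them, and the side at $d$ the second. In this sense we have a matching covering $P\cup P'$.

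Let $t$ be the measure of the points of $P'$ matched outside $P'$. Call the sides $p$ and $q$, and put $x=|p|-\frac12+t$ and $y=|q|-\frac12+t$, so that $x+y=2t$. If one of these is non-positive, say $x$, place $p$ at $d$ symmetrically on the edges inside $P'$. Otherwise name the sides so that $\sigma_px\le\sigma_qy$. Fill the edges inside $P'$ with $p$, and spread its remaining mass $x$ evenly over the edges leaving $P'$. On these edges $r+r'=y/t$ and $|r-r'|=\sigma_px/t$, so the capacities are respected. In both cases~\eqref{eq:balance} holds on every edge. The total value is at least $1-|p|=|q|$, so $q$ can be placed at $c$.
\end{proof}

\subsection{Neighbourhoods which cannot be matched}

\begin{lemma}\label{lem:dual}
Suppose that a side $q$ cannot be placed with its first load in $P$ and its total load at most $\kappa$, where $\kappa\ge0$. Then there are a set $Z_0$ and a function $y\ge0$ with $\int\kappa y<1$ such that
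\[
y\ge\frac1{|q|}\text{ outside }Z_0,\qquad y\ge\frac1{q_2}\text{ on }N(Z_0\cap P),\qquad y\ge\frac1{q_1}\text{ on }P\cap N(Z_0)\text{ if }q_1\le q_2.
\]
\end{lemma}

\begin{proof}
Duality gives $y_0\ge0$ with $\int\kappa y_0<1$ such that $u=y_0-1/|q|$ satisfies $q_1u(v)+q_2u(w)\ge0$ for all $v\in P$ and $w\in N(v)$. Choose $s$ uniformly from $(0,1/|q|)$ and put $Z_0=\{u<-s\}$. Let $y$ be the least non-negative function satisfying the three bounds. It suffices to show that $\mathbf Ey\le y_0$.

A point with $u<0$ is subject only to the first bound, and there $\mathbf Ey=y_0$. Consider a point with $u\ge0$. If it lies in $P$ and $q_1\le q_2$, then $y$ is raised above $1/|q|$ with probability at most $|q|q_1u/q_2$, and by $q_2/(|q|q_1)$. Otherwise it is raised with probability at most $|q|q_2u/q_1$, and by $q_1/(|q|q_2)$. In both cases $\mathbf Ey\le1/|q|+u=y_0$.
\end{proof}

\begin{lemma}\label{lem:deficient}
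Let $c$ be high, and let $P\subseteq N(c)$ have measure $1$ and satisfy
\begin{equation}\label{eq:cheap}
\int_{P\cap\Low}\frac{2\beta}{h}<1.
\end{equation}
If $P\cap I$ contains a point which is not low, then there is a fractional tree.
\end{lemma}

\begin{proof}
Suppose that there is none. We try the two sides at $c$ in turn. The failure of the first attempt will give the information needed for the second.

\emph{Step 1: the first attempt.} By~\eqref{eq:cheap}, spreading each point of $P\cap\Low$ evenly over its high neighbours gives density less than $1$. So we can assign to the points of $P\cap\Low$ distinct high neighbours, their \emph{owners}. In particular $P\cap\Low\cap I$ can be matched into $Q$. The matchable subsets of $I$ have the exchange property of a transversal matroid. We may therefore choose a matching which matches $Q$ into $I$, covers $P\cap\Low$, and covers as much of $P$ as possible.

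If it covers $P$, Lemma~\ref{lem:matching} applies with any $d\in(P\cap I)\setminus\Low$, since $N(d)\cap I=\emptyset$. So some points of $P$ are \emph{uncovered}, and none of these is low. Let $Z\subseteq I$ consist of the points reachable from them by alternating paths. By maximality $Z\subseteq P$, and $N(Z)$ is matched into $Z$. Thus $|N(Z)|<|Z|\le1$, and no point of $Z$ is high.

Take an uncovered point $d$ and a set $D\subseteq N(d)$ of measure $\frac12$, and let $D'\subseteq Z$ be the set of partners of $D$. Name the sides so that $|p_1-p_2|\le|q_1-q_2|$. Then $p_1,p_2\le\frac12$. Place $p$ at $d$ evenly on the matching edges between $D$ and $D'$. Let $\kappa$ be the remaining capacity, and write $\kappa(X)=\int_X\kappa$. Condition~\eqref{eq:balance} holds on every matching edge.

As $q$ cannot be placed at $c$, Lemma~\ref{lem:dual} gives $Z_0$ and $y$. Each matching edge contributes to $\int\kappa y$ at least its value divided by $|q|$. This is immediate unless both its ends are in $P$ and one is in $Z_0$. In that case the other end has $y\ge1/\min\{q_1,q_2\}$, and~\eqref{eq:balance} gives $\min\{r,r'\}\ge(r+r')\min\{q_1,q_2\}/|q|$. If no uncovered point were in $Z_0$, we would get $\int\kappa y\ge(1-|p|)/|q|=1$. So there is an uncovered point $d_1\in Z_0$. Fix $D_1\subseteq N(d_1)$ of measure $\frac12$.

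The load on $D_1$ is at most $p_1$, so $(\frac12-p_1)/q_2<1$. This means $q_2-q_1>p_2-p_1$, which forces $q_2>q_1$. We may now write $p=(a_1,a_2)$ and $q=(b_1,b_2)$, with $a_1+b_2=\beta$. Put
\[
b=b_1+b_2,\quad \Delta=b_2-b_1,\quad \gamma=\beta-\tfrac12,\quad \bar a=\max\{a_1,a_2\},\quad \lambda=\frac{\frac12-a_1}{b_2}=1-\frac\gamma{b_2}.
\]
From $|a_1-a_2|\le\Delta$ we obtain
\begin{equation}\label{eq:numbers}
0<\gamma\le\Delta,\qquad 0\le1-2\bar a-2b_1\le\Delta,\qquad \lambda b_1+(1-\lambda)b=\tfrac12-a_2,\qquad \frac{b_2}b\ge2\gamma.
\end{equation}
For the last inequality use $b_2/b\ge2b_2$ if $b\le\frac12$, and $b_1/b\le2b_1\le1-2\gamma$ otherwise.

\emph{Step 2: every $s\in P$ has $h(s)<b_1$.} Otherwise start afresh, and place the first load of $q$ on a set of high neighbours of $s$ of measure $b_1$. Matching edges between $D$ and $D'$ of measure at least $\frac12-b_1\ge\bar a$ remain untouched. Place $p$ at $c$ on these edges and finish by~\eqref{eq:last}.

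Let $h_1$ be the measure of the high points of $D_1$. Taking $s=d_1$ shows that $h_1<b_1$.

\emph{Step 3: good points.} Put $R=P\cap N(Z_0)$, and call the points of $P\setminus(R\cup\Low)$ \emph{good}. No good point lies in $D_1$. Each good point $v$ has neighbours of measure at least $\lambda b_1$ in $D_1$. Otherwise, since $N(v)$ misses $Z_0$, and since at most $a_1$ of the total load $a_1+a_2$ lies on $D_1$,
\[
\int\kappa y\ge\frac{\kappa(D_1)}{b_2}+\frac{\kappa(N(v)\setminus D_1)}b\ge\frac{\frac12-a_1}{b_2}+\frac{\frac12-\lambda b_1-a_2}b=1.
\]

We claim that
\begin{equation}\label{eq:good}
\text{the points of $P$ which are not good have measure at most }b_1+\bar a+h_1.
\end{equation}
Let $\ell=|(P\cap\Low)\setminus R|$. If $\ell>0$, then by~\eqref{eq:cheap} this set contains a point $s$ with $h(s)\ge2\beta\ell$. Let $O$ be the set of its high neighbours outside $D_1$. If $\ell=0$, let $O=\emptyset$. Put $h_2=|O|$. Then $h_2<b_1$ and $\ell\le h_1+h_2/(2\beta)$. The set $O$ misses $Z_0$ and $D'$, so the load on $D_1\cup O$ is at most $a_1$. Also $\kappa\ge1-2\bar a$ everywhere. Therefore
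\[
1>\int\kappa y\ge\lambda+\frac{h_2}b+(1-2\bar a)|R|\Big(\frac1{b_1}-\frac1{b_2}\Big).
\]
By~\eqref{eq:numbers} we have $b_1/(1-2\bar a)\le b_1+\bar a$ and $b_2/b\ge2\gamma$. It follows that
\[
|R|+\ell-h_1\le\frac\gamma\Delta(1-2h_2)(b_1+\bar a)+\frac{h_2}{2\beta}.
\]
The right side is affine in $h_2\in[0,b_1]$. At $h_2=0$ it is at most $b_1+\bar a$. At $h_2=b_1$ we use $(1-2b_1)(b_1+\bar a)\le\bar a+b_1\Delta$, and get at most $\bar a+b_1(\beta-\frac12+\frac1{2\beta})\le\bar a+b_1$. This proves~\eqref{eq:good}.

\emph{Step 4: the second attempt.} We start afresh, and place $p$ at $c$ and $q$ at $d_1$. By the minimax theorem it suffices to find, for each price function $z\ge0$, flows whose load has total price at most $\int z$. Let $v_a$ be a cheapest point of $P\setminus\Low$, and let $v_b$ be a cheapest good point. Moving load from $P\setminus\Low$ to $v_a$, or from a good point to $v_b$, does not increase its price. So we may pretend that all of $P\setminus\Low$ is adjacent to $N(v_a)$ and that all good points are adjacent to $N(v_b)$, and look for a placement of density at most $1$ under this assumption.

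Put $\varphi=\max\{\lambda,h_1/b_1\}<1$. Choose $E\subseteq D_1$ of measure $\varphi b_1$, consisting of all high points of $D_1$ and otherwise of neighbours of $v_b$. Fill $E$ with first load of $q$. Of the corresponding second load, the amount $h_1b_2/b_1\ge h_1$ belongs to high points and will be placed last. The rest is at most $\varphi b_2-h_1$ and will go to good points. The remaining fraction $1-\varphi$ of $q$ needs matching edges at $D_1\setminus E$ of measure $(1-\varphi)b_2$. By~\eqref{eq:numbers} there are enough such edges, with a surplus of at least $a_2$.

If $a_1\le a_2$, place $p$ on the surplus edges, with its first load on their ends in $Z$. By~\eqref{eq:good} the good points have measure at least $a_1+b_2-h_1$, and they carry load at most $a_1+(1-\varphi)b_2$. So they have room for $\varphi b_2-h_1$, and we finish by~\eqref{eq:last}.

Suppose that $a_1>a_2$. Reserve a subset of $N(v_a)\setminus E$ of measure $a_2$ for the second load of $p$, and choose the matching edges for $q$ to avoid it. Let $L$ consist of the points of $P\cap\Low$ whose owners lie outside $D_1$. Then $|(P\cap\Low)\setminus L|\le h_1$. The owners of $L$ are high, so they lie outside $Z$ and carry no load of $q$.

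Place as large a fraction $\tau$ of $p$ as possible on the edges from $L$ to the owners, while keeping capacity $(1-\tau)a_2$ reserved in $N(v_a)$. If $\tau<1$, then $L$ has no spare capacity. Indeed, an owner receives density at most $a_2/a_1<1$ in this way. So a point of $L$ with spare capacity would allow us to increase $\tau$, releasing reserved capacity at its owner if necessary.

The good points have measure at least $a_2+b_2-h_1$. Counting the reserve, they carry at most $a_2+(1-\varphi)b_2$. So the second load intended for them fits, and we place it. If $\tau<1$, the mass not yet placed or reserved is $(1-\tau)a_1+h_1b_2/b_1$. The set $P$ has at least this much spare capacity, of which at most $h_1$ is on low points. So the remaining first load of $p$ fits on $P\setminus\Low$, and its second load takes the reserve. We finish by~\eqref{eq:last}. In both cases we have found a fractional tree, a contradiction.
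\end{proof}

\subsection{Proof of Proposition~\ref{prop:frac}}

Call a set $X$ \emph{light} if $\int_{X\cap\Low}1/\deg\le1$. If the low points of a light set spread one unit each evenly over their neighbours, no point receives more than $1$. Call a point \emph{strong} if its neighbourhood contains a light set of measure $\frac12$, and \emph{weak} otherwise. Low points are weak. If $x$ is weak but not low, then
\begin{equation}\label{eq:weak}
\int_{N(x)\cap\Low}\frac1\deg>2\deg(x).
\end{equation}
To see this, take the subset of $N(x)$ of measure $\frac12$ with the least integral. Its integral exceeds $1$. Hence the rest of $N(x)$ consists of low points, on which $1/\deg>2$.

\emph{Proof of (a).} Let $h^*(v)$ be the measure of the strong high neighbours of $v$. Give charge $2$ to each low point. A low point $s$ first pays at rate $1/\deg(s)$ to its weak high neighbours, and at rate $2\alpha/\deg(s)$ to its weak neighbours which are neither high nor low. Next, each weak point which is not low spreads charge $2\alpha$ evenly over its strong high neighbours. By~\eqref{eq:weak} it can afford this, and a weak high point $x$ keeps at least $2\deg(x)-1$. Finally, each low point spreads its remaining charge evenly over its strong high neighbours.

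Let $s$ be low with $h^*(s)>0$, and let $u$ be the proportion of its neighbours that are weak and high. Then $1-u\ge h^*(s)/h(s)$. So the charge spread by $s$ in the last step is at least
\[
2-u-2\alpha(1-u)=2\beta(1-u)+u\ge\max\{1,\ 2\beta h^*(s)/h(s)\}.
\]
Thus a strong high point is paid at rate at least $2\alpha/h^*$ by each weak neighbour, and at least $2\beta/h$ by each low neighbour. By hypothesis (a), some strong high point $c$ receives less than $2\deg(c)-1$.

Suppose that all neighbours of $c$ are weak. Then the mean of $1/h^*$ over $N(c)$ is less than $1/\alpha$, so some $d\in N(c)$ has $h^*(d)>\alpha$. Name the sides so that $a_2+b_1=\alpha$. Place $(a_1,a_2)$ at $c$ by choosing a uniform neighbour of $c$ and then a uniform strong high neighbour of that point. Spread the first load of $(b_1,b_2)$ evenly over the strong high neighbours of $d$. The load is at most $a_1$ on $N(c)$, and at most $(a_2+b_1)/\alpha=1$ on the strong high points. These two sets are disjoint, so we finish by~\eqref{eq:last}.

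So let $d$ be a strong neighbour of $c$, with a light set $P'\subseteq N(d)$ of measure $\frac12$. Choose $P\subseteq N(c)$ of measure $1$ minimising the integral in~\eqref{eq:cheap}. If this integral were at least $1$, then $N(c)\setminus P$ would consist of low points, which pay at rate more than $2$. Then $c$ would receive at least $2\deg(c)-1$. Hence~\eqref{eq:cheap} holds, and in particular $P$ is light.

By Lemma~\ref{lem:deficient} we may assume that $P\cap I\subseteq\Low$. Let the low points of $(P\cup P')\cap I$ spread evenly over their neighbours. The other points of this set lie in $P'\setminus P$ and have degree at least $\frac12=|P'|$. So they can be spread without any point receiving more than $1$ from $P'$. Lemma~\ref{lem:matching} gives a fractional tree.

\emph{Proof of (b).} Call the points which are not high \emph{small}, and delete the edges between them. Define light, strong and weak as above, with small points in place of low ones. Give each small point charge $1$, spread evenly over its neighbours. A weak high point receives more than $2$, as its neighbourhood contains two disjoint sets of measure $\frac12$. Let it spread charge $1$ evenly over its high neighbours. The high neighbours of any weak point have measure less than $\frac12$, so all weak points pay at rate more than $2$.

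By hypothesis (b), some high point $c$ ends with charge less than $1$. Then $c$ is strong, $N(c)$ is light, and $c$ has a strong neighbour $d$. Take $P\subseteq N(c)$ of measure $1$ and a light $P'\subseteq N(d)$ of measure $\frac12$. If $P\cap I$ contains no high point, we conclude as in the last paragraph of (a). Otherwise replace $d$ by such a point, and take any $P'\subseteq N(d)\subseteq Q$ of measure $\frac12$. Spread the small points of $P\cap I$ evenly, and then its high points over the remaining capacity. Lemma~\ref{lem:matching} applies again.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $\phi_k(x)$ equal $2x/k-1$ for $x\ge k$, equal $0$ for $k/2\le x<k$, and equal $-2$ for $x<k/2$. Then~\eqref{eq:main} says that $\sum_v\phi_k(\deg_G(v))\ge\eps n$. Suppose that $G$ avoids a tree of order at most $(1-\eps)k$. Apply Theorem~\ref{thm:removal} with $\eps'=\eps/20$ to obtain $\mathbf p$ and $H$. The entries of $\mathbf p$ sum to at most $k'=(1-\eps/2)k$.

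A vertex whose degree changes by at most $\eps'k$ satisfies $\phi_{k'}(\deg_H(v))\ge\phi_k(\deg_G(v))-2\eps'$. There are at most $2\eps'n$ other vertices in $H$, including the new ones. By (ii) and (iii), their total degree in $H$ is at least their total degree in $G$ minus $3\eps'kn$. For these vertices we use $\phi_{k'}(x)\ge2x/k-3$ and $\phi_k(x)\le2x/k$. Altogether,
\[
\sum_{v\in V(H)}\phi_{k'}(\deg_H(v))\ge\eps n-14\eps'n>0.
\]
By Proposition~\ref{prop:frac}(a), $H$ contains a fractional $\mathbf p$-tree. This contradiction proves the theorem.\qed

\medskip
The main theorem of~\cite{HKPSSS} follows in the same way. Suppose that $G$ has at least $(\frac12+\eps)n$ vertices of degree at least $(1+\eps)k$, and avoids a tree of order $k$. Apply Theorem~\ref{thm:removal} with $\eps/4$. More than half of the vertices of $H$ have degree at least $(1+\eps/2)k$, and the entries of $\mathbf p$ sum to at most this number. This contradicts Proposition~\ref{prop:frac}(b).

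\end{document}
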